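# Linear iterative functional equations of any order in several variables, with applications to combinatorics

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $R$ be a dominant rational self-map of $\mathbb C^m$ that fixes the origin and has no nonconstant invariant rational function. We consider formal series $f$ such that $f,\ f\circ R,\dots,\ f\circ R^n$ satisfy a linear equation with rational coefficients. If the eigenvalues of $R'(0)$ have modulus at most $1$, we prove that $f$ is algebraic or differentially transcendental. For arbitrary eigenvalues, this dichotomy fails exactly when $R$ is related to an endomorphism of a semi-abelian variety. The order of the equation, the number of variables and the degree of $R$ are unrestricted.

We give applications to AVL trees and to formal first integrals. The proof combines difference Galois theory with a nilpotency theorem for connections invariant under a rational map.

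## 1. Introduction

When a combinatorial class is built by repeated substitution, its generating function satisfies an equation relating $f$ to $f\circ R$. There is one variable for each type of atom, so many natural examples involve several variables. This paper determines when the solution of such an equation can also satisfy differential equations.

Write $x=(x_1,\dots,x_m)$ and $\partial_i=\partial/\partial x_i$, and let $\mathbb C((x))$ be the fraction field of $\mathbb C[[x]]$. A series $f\in\mathbb C((x))$ is *differentially algebraic* if its partial derivatives of all orders generate a field of finite transcendence degree over $\mathbb C(x)$. Equivalently, $f$ satisfies an algebraic differential equation over $\mathbb C(x)$ in each variable. Otherwise $f$ is *differentially transcendental*.

We begin with the statement used in applications. The complete classification and the earlier literature are discussed in §1.2.

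### 1.1. The dichotomy and its use in combinatorics

We fix $R\in\mathbb C(x)^m$, write $R^n$ for its iterates, and assume:

> $(\mathcal R)$ The map $R$ is regular at $0$, $R(0)=0$, and its Jacobian determinant is not identically zero. Every $g\in\mathbb C(x)$ with $g\circ R=g$ is constant.

The *multipliers* of $R$ are the eigenvalues of $R'(0)$. A *linear iterative equation* is an equation
$$a_0f+a_1\,f\circ R+\dots+a_n\,f\circ R^n=b,\qquad a_i,b\in\mathbb C(x),\quad a_n\ne0 .$$

**Theorem A.** *Assume $(\mathcal R)$, and suppose that all multipliers have modulus at most $1$. If $f\in\mathbb C((x))$ satisfies a linear iterative equation, then $f$ is algebraic over $\mathbb C(x)$ or differentially transcendental.*

For $m=1$, the last condition in $(\mathcal R)$ says that no iterate of $R$ is the identity. Di Vizio, Fernandes and Mishna [DFM] treat $m=n=1$, with $R'(0)$ zero or a root of unity. They show that a differentially algebraic solution satisfies $f'=\alpha f+\beta$ with $\alpha,\beta$ rational, and ask whether it must be algebraic. Theorem A answers this positively, in every order and dimension.

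A condition on invariants is needed: if $g$ is a nonconstant rational invariant regular at $0$, then $e^g$ violates the dichotomy. The rationality of $R$ is also needed. Indeed, Landen's transformation is an equation of order $1$ for the complete elliptic integral, with $R$ algebraic and $R'(0)=0$.

**Balanced trees.** A binary tree is an *AVL tree* if, at each node, the heights of the two subtrees differ by at most $1$. Let $x$ mark the nodes with no child and $y$ those with one child. The trees of height $n$ are counted by the polynomials $h_n$, where $h_{-1}=y$, $h_0=x$ and $h_{n+1}=h_n^2+2h_nh_{n-1}$. Hence $T=\sum_{n\ge0}h_n$ satisfies the classical equation
$$T(x,y)=x+T(x^2+2xy,\,x).$$

**Theorem 1.1.** *The series $T$ satisfies no algebraic differential equation over $\mathbb C(x,y)$ with respect to $x$, and none with respect to $y$.*

*Proof.* Both multipliers of $R=(x^2+2xy,x)$ are zero. Let $\varphi$ be the golden ratio, and let $\nu$ be the monomial valuation with $\nu(x)=\varphi$, $\nu(y)=1$. It has residue field $\mathbb C$, and $\nu(g\circ R)=\varphi\,\nu(g)$. A nonconstant invariant $g$ would have $\nu(g-c)=0$ for all $c\in\mathbb C$, which is impossible. So $(\mathcal R)$ holds.

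Suppose that $T$ is algebraic. Composing its minimal polynomial with $R$ shows that the mean of its conjugates satisfies the same equation as $T$. Their difference is an algebraic invariant, hence constant (§2.1). So $T$ is rational.

Let $\rho\in(0,1]$ be the radius of convergence of $T(t,0)$. Since $h_{n+1}\ge h_n^2$, convergence forces $h_n(t,0)<1$ for $0<t<\rho$, so $h_n(\rho,0)\le1$. Moreover $h_n(t,0)$ vanishes to order at least $(3/2)^n$ at $0$. Thus, as $t\uparrow\rho$,
$$T(t,0)\le\sum_n(t/\rho)^{(3/2)^n}=O\big(|\log(\rho-t)|\big).$$
But by Pringsheim's theorem the rational function $T(t,0)$ has a pole at $\rho$. So $T$ is not algebraic, and by Theorem A it cannot satisfy differential equations in both variables.

Finally, $(\partial_x^nT)\circ R=(2x)^{-n}\partial_y^n(T-x)$. Hence $T$ satisfies an equation in one variable if and only if it does in the other. ∎

This argument does not decide the nature of the specialization $T(x,0)$.

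**First integrals.** Since algebraic invariants are constant, the equation $f\circ R=f$ gives the following.

**Corollary 1.2.** *Under the hypotheses of Theorem A, every nonconstant $f\in\mathbb C((x))$ with $f\circ R=f$ is differentially transcendental.*

For maps satisfying $(\mathcal R)$, this covers Birkhoff's formal invariant at a nonresonant elliptic fixed point of an area-preserving map. It also covers the limit of a quadratically convergent iteration of rational means, as a function of the initial values.

### 1.2. Overview of the theoretical results

Say that $R$ has a *group factor at $0$* if there exist:

- a normal variety $X$ with a finite surjective morphism to $\mathbb C^m$, and a point $o\in X$ above $0$;
- a rational self-map $\phi$ of $X$ that lifts an iterate of $R$, is regular at $o$, and fixes $o$;
- a semi-abelian variety $A$, an endomorphism $\alpha$ of $A$, and a nonconstant rational map $\pi:X\dashrightarrow A$, regular at $o$, with $\pi(o)=0$ and $\pi\circ\phi=\alpha\circ\pi$.

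The simplest example is $R(t)=(1+t)^2-1$, for which $f=\log(1+t)$ satisfies $f\circ R=2f$.

**Theorem B.** *Assume $(\mathcal R)$. The following are equivalent:*

1. *Some linear iterative equation has a transcendental, differentially algebraic solution in $\mathbb C((x))$.*
2. *$R$ has a group factor at $0$.*

*In this case some monomial in the multipliers is an algebraic integer of modulus greater than $1$.*

The last assertion gives Theorem A. The global ingredient of the proof is the following result.

**Theorem C.** *Let $\phi$ be a dominant rational self-map of an irreducible complex variety $X$, with no nonconstant invariant rational function. Let $E$ be an integrable connection over $\mathbb C(X)$, possibly irregular, with $\phi^*E\cong E$. Then the identity component of its differential Galois group is nilpotent.*

The closest earlier results are these.

1. Adamczewski, Dreyfus and Hardouin [ADH] prove the dichotomy in every order, in one variable, for the shift, $q$-dilation and Mahler operators. They use the Galois theory of [HS] and the theorem of Schäfke and Singer [SS] on compatible differential and difference systems. Theorem C plays the role of [SS] here.
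2. For general rational maps in one variable, Ritt [Ri] and Becker–Bergweiler [BB] treat the equations of Schröder, Abel and Böttcher, and [DFM] treat order $1$. The exceptional maps in Ritt's theorem have group factors.
3. In several variables, Brechler [Br] proves a rational–transcendental dichotomy for Mahler functions, where $R$ is monomial. Lo Bianco, Pereira, Rousseau and Touzet [LPRT] study rational maps preserving transversely projective foliations, which correspond to connections of rank two.

**On the proof of Theorem C.** The deepest input is a theorem from the preprint [CDY] of Cadorel, Deng and Yamanoi, which makes the monodromy solvable. Descending a self-map along a Shafarevich map is an idea found in [NZ]; compare also [LPRT]. Irregular singularities are handled by reduction modulo primes. The last step is related to the arguments on solvable monodromy in [CDY].

**On the proof of Theorem B.** In general there are no rational derivations commuting with $R$. Instead, we compare the $\partial_i$ with derivations supplied by the difference Galois group. Their differences produce an invariant connection, much as Cassidy's theorem produces one in [HS, ADH]. Theorem C then reduces the problem to closed $1$-forms, which we study at the fixed point.

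## 2. Technical background

### 2.1. Stable fields and invariant connections

Let $K_0$ be a finitely generated field over $\mathbb C$, with a $\mathbb C$-endomorphism $\sigma$ whose invariants are constant. Extend $\sigma$ to an automorphism of an algebraic closure $\mathbf K$.

Every periodic element of $\mathbf K$ is constant. Indeed, the coefficients of its minimal polynomial are periodic, and the symmetric functions of their orbits are invariant.

A finite extension $K\subset\mathbf K$ of $K_0$ is *stable* if some power of $\sigma$ maps it into itself. Composita of stable fields are stable. When passing to a stable field we replace $\sigma$ by such a power, and write $K=\mathbb C(X)$, $\sigma=\phi^*$.

Connections are integrable and of finite rank. We write $\operatorname{Gal}(E)$ for the differential Galois group, and call $E$ *invariant* if $\sigma^*E\cong E$. The monodromy group $\Gamma$ of $E$ is computed on any small enough Zariski open set $U\subset X$.

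A linear group is *neat* if the eigenvalues of each element generate a torsion-free group. A neat group has connected Zariski closure, and its images under algebraic homomorphisms are torsion-free. Every finitely generated subgroup of $\mathrm{GL}_n(\mathbb C)$ has a neat subgroup of finite index [Ra, Ch. VI].

**Lemma 2.1.** *If $E$ is invariant, then over some stable extension $\operatorname{Gal}(E)$ is connected and $\Gamma$ is neat.*

*Proof.* Let $K_1$ be the smallest extension over which the Galois group is connected. Let $K_2$ correspond to the intersection of the kernels of all homomorphisms from $\Gamma$ to groups of order at most $n$. This subgroup has finite index, and is neat for large $n$.

Both constructions commute with automorphisms of $\mathbf K$ over $\mathbb C$, and increase under finite extension of the base field. Now $\sigma$ transports $E$ to a connection over $\sigma K$, whose extension to $K$ is isomorphic to $E$. Hence $\sigma K_i\subset K_i$, and we take $K_1K_2$. ∎

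We also use a standard fact about groups:

> (N) A proper closed subgroup of a connected nilpotent linear algebraic group lies in the kernel of a homomorphism onto $\mathbb G_a$ or $\mathbb G_m$.

### 2.2. Closed forms and commutative groups

The construction in the next lemma is classical; see [FW].

**Lemma 2.2.** *Let $\omega_1,\dots,\omega_r$ be closed rational $1$-forms on a variety. On a dense open set $U$ there is a morphism $\pi:U\to A$ to a connected commutative algebraic group, with $\omega_j=\pi^*\eta_j$ for translation-invariant forms $\eta_j$, such that:*

1. *an irreducible subvariety of $A$ on which all the $\eta_j$ vanish is a point;*
2. *the differences of points of $\pi(U)$ generate $A$, and $\pi_1(U)\to\pi_1(A)$ is onto;*
3. *if a dominant rational self-map $\phi$ satisfies $\phi^*\omega_j=\lambda\omega_j$ for all $j$, then $\pi\circ\phi=\alpha\circ\pi+\tau$ with $\alpha\in\operatorname{End}A$ and $\tau\in A$. If $\lambda=1$, then $\alpha=\mathrm{id}$.*

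*Proof.* Take $U$ smooth and affine. Pull back to its quasi-Albanese variety the universal vector extension of the abelian quotient. The Albanese map lifts to the resulting group $A_1$, and the invariant forms of $A_1$ represent all of $H^1(U,\mathbb C)$. So the $\omega_j$ come from invariant forms on $A_1\times\mathbb G_a^r$.

After a translation, pass to the subgroup generated by differences of image points. Divide by the largest connected subgroup on which the forms vanish. This gives (1), since a subvariety on which the forms vanish generates a subgroup on which they vanish. The image of $\pi_1(U)$ has finite index, because an alternating sum map $U^{2n}\to A$ is dominant. Passing to the corresponding cover gives (2).

For (3), let $B\subset A\times A$ be generated by differences of points in the image of $(\pi,\pi\circ\phi)$. On $B$ we have $p_2^*\eta_j=\lambda p_1^*\eta_j$. So $p_1:B\to A$ is an isogeny by (1), and an isomorphism by (2). Put $\alpha=p_2p_1^{-1}$. If $\lambda=1$, the forms vanish on the image of $\alpha-\mathrm{id}$, which is therefore zero. ∎

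**Lemma 2.3.** *In the setting of §2.1, suppose that $\sigma\omega_j=\omega_j$ for all $j$. Then $\mathbb Z\tau$ is Zariski dense in $A$, the map $\pi$ is dominant, and $\mathbb C(A)$ is algebraically closed in $K$.*

*Proof.* The map $X\dashrightarrow A/\overline{\mathbb Z\tau}$ is invariant, hence constant, so $\mathbb Z\tau$ is dense. The closure of the image of $\pi$ is stable under $\tau$, so it equals $A$.

On the algebraic closure of $\mathbb C(A)$ in $K$, the map $\sigma$ is an automorphism. The branch divisor of the corresponding cover of $A$ is thus stable under $\tau$, hence empty. This cover is étale by purity, and trivial by Lemma 2.2(2). ∎

For complete local rings, differentials are understood to be continuous.

**Lemma 2.4.** *Let $(A,\eta)$ be as in Lemma 2.2, with $r=1$.*

1. *If $\gamma\in A(\mathbb C((t)))$ and $\gamma^*\eta$ has no pole, then $\gamma\in A(\mathbb C[[t]])$.*
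2. *Let $\mathcal O$ be a complete normal noetherian local $\mathbb C$-domain with residue field $\mathbb C$. If $\gamma\in A(\operatorname{Frac}\mathcal O)$ and $\gamma^*\eta=0$, then $\gamma\in A(\mathcal O)$.*

*Proof.* (1) The image of $\gamma$ in the abelian quotient is integral and lifts to an integral point of $A$. Subtracting this point, we may assume that $\gamma$ lies in the linear part of $A$. By Lemma 2.2(1), this part is $\mathbb G_m^s$ times at most one factor $\mathbb G_a$. On it $\eta=\sum c_i\,dy_i/y_i+dz$, with $\mathbb Q$-independent $c_i$. The residue $\sum c_i\operatorname{ord}y_i$ vanishes, so the $y_i$ are units. Then $z$, if present, has no pole.

(2) By Hironaka's theorem there is a projective birational map $Y\to\operatorname{Spec}\mathcal O$, with $Y$ regular, such that $\gamma$ extends to a morphism from $Y$ to a compactification of $A$. Applying (1) to a general arc through each closed point gives $\gamma(Y)\subset A$. The closed fibre is connected and $\eta$ vanishes on its image, so this image is a point. Thus $Y$ maps into an affine neighbourhood of that point. We conclude because $H^0(Y,\mathcal O_Y)=\mathcal O$. ∎

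### 2.3. Results quoted from geometry

**(Q1)** Let $U$ be smooth and quasi-projective, and let $\varrho$ be a representation of $\pi_1(U)$. There is a dominant rational map $U\dashrightarrow Y$ with connected general fibres, the *Shafarevich map*, with the following property. A subvariety through a very general point is contracted exactly when $\varrho$ has finite image on the fundamental group of its normalization [Ko, Theorem 4.1]. Call $\varrho$ *big* if only points are contracted.

**(Q2)** A smooth quasi-projective variety with a big, Zariski dense representation in a complex semisimple group is of log general type [CDY, Theorem A].

**(Q3)** A variety $Y$ of log general type has finitely many dominant *strictly rational* self-maps [Ts]. These are the rational maps that become morphisms to $Y$ after a proper birational modification of the source.

**(Q4)** Spread a connection out over a finitely generated ring $B\subset\mathbb C$. At the closed points of a dense open subset of $\operatorname{Spec}B$, the spectral variety of its $p$-curvature is Lagrangian [Bi, Theorem 2.2.1]. On a curve, if the $p$-curvature is nilpotent at a Zariski dense set of closed points, the singularities are regular [Ka, Theorem 13.0 and its proof].

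**(Q5)** For a connection on a smooth family, relative de Rham cohomology is generically a vector bundle with connection and commutes with base change [AB, Ch. III]. For constant coefficients, this Gauss–Manin connection is regular singular [De1]. Its rank one subconnections have finite monodromy, by [De2, 4.2.8] applied to the graded pieces of the weight filtration.

## 3. Proof of Theorem C

By Lemma 2.1 we may assume that $\operatorname{Gal}(E)$ is connected and that $\Gamma$ is neat. These properties persist over finite extensions.

### 3.1. The monodromy

**Proposition 3.1.** *The connected group $\overline\Gamma$ is solvable.*

*Proof.* Suppose not. Let $\varrho$ be the representation of $\pi_1(U)$ in the quotient of $\overline\Gamma$ by its radical. Its image is torsion-free and Zariski dense. The isomorphism $\phi^*E\cong E$ conjugates $\overline\Gamma$ onto itself. So $\varrho$ and $\varrho\circ\phi_*$ have the same kernel, on an open set where both are defined.

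Apply (Q1), and shrink the Shafarevich map to a topological fibration over a smooth variety $Y_0$. The monodromy on the fibres is finite, hence trivial. So $\varrho$ descends to a big representation $\varrho_Y$ on $Y_0$, and $\dim Y_0>0$. The map $\phi$ sends very general fibres into fibres, so it induces a dominant rational self-map $\phi_Y$. Loops with trivial monodromy are sent by $\phi_Y$ to loops with trivial monodromy.

Choose a simple normal crossings compactification $\overline Y$ of $Y_0$. At a point on $s$ boundary components, the local monodromy is a homomorphism on $\mathbb Z^s$ with saturated kernel. Subdivide the cone complex of the boundary along these kernels. After the corresponding toroidal blow-up, each kernel meets the positive orthant in a face.

Let $Y$ be the complement in $\overline Y$ of the components with nontrivial monodromy. Then $\varrho_Y$ extends to $Y$, so $Y$ is of log general type by (Q2). Moreover, every small punctured disc in $Y_0$ with centre in $\overline Y\setminus Y$ has nontrivial monodromy.

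Consequently no iterate of $\phi_Y$ sends a general disc centred in $Y$ to one centred outside $Y$. All iterates are therefore strictly rational. By (Q3) they are finite in number, so the functions on $Y$ are periodic. This contradicts §2.1. ∎

### 3.2. The case of a translation

**Lemma 3.2.** *Let $A$ be a connected commutative algebraic group, and let $\mathbb Z\tau$ be dense in $A$. A connection $M$ over $\mathbb C(A)$ that is invariant under translation by $\tau$ has commutative Galois group.*

*Proof.* Let $s:A\times A\to A$ be addition. Over an open subset of the second factor, let $H$ be the connection formed by the homomorphisms $p_1^*M\to s^*M$ that are horizontal along the first factor. By (Q5), its fibre at a general $g$ is $\operatorname{Hom}_\nabla(M,g^*M)$. This holds at some $g=n\tau$, where the fibre contains an isomorphism. Hence evaluation gives a horizontal surjection $p_1^*M\otimes p_2^*H\to s^*M$ on a dense open set.

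Restrict to the two coordinate slices through a general point. This gives two subgroups of $\operatorname{Gal}(p_1^*M\oplus p_2^*H)$. Each acts trivially on one summand, so they commute. Each maps onto $\operatorname{Gal}(s^*M)=\operatorname{Gal}(M)$, because $s$ restricts to a translation on either slice. So $\operatorname{Gal}(M)$ is commutative. ∎

### 3.3. End of the proof of Theorem C

**Step 1.** *Over a stable extension, there are finitely many closed $\sigma$-invariant $1$-forms such that $E$ is regular singular, with unipotent monodromy, on every smooth subvariety of $U$ on which they vanish.*

By Proposition 3.1, the composition factors of the monodromy are characters. They are permuted by $\phi$, so we may assume that each is fixed. Their images are finitely generated and torsion-free. They are therefore given by finitely many $\phi$-invariant classes in $H^1(U,\mathbb Z)$.

By Hodge theory [De2], each class is uniquely $\omega+\overline{\omega'}$, with $\omega$ logarithmic and $\omega'$ holomorphic on a compactification. These forms are closed, and they are invariant by uniqueness. Where they all vanish, the monodromy is unipotent.

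For regularity, shrink $U$ so that it has étale coordinates and $E$ is free, of rank $n$. Spread out over a finitely generated ring $B$ the connection, a normal crossings compactification, $\phi$, and the isomorphism $\phi^*E\cong E$. At a closed point $b$ of characteristic $p$, the $p$-curvature matrices $\psi_i=\nabla(\partial_i)^p$ commute and are horizontal. Hence
$$\det\Big(Z^p-\sum_i v_i^p\psi_i\Big)=Q_b(Z,v)^p$$
for a polynomial $Q_b$ in $Z$ and the tangent vector $v$. It is invariant under $\phi$, and is a product of linear forms over an algebraic closure of the function field.

The entries of $\psi_i$ have poles of order $O(p)$ along the boundary. So the coefficients of $Q_b$ have poles of order bounded independently of $b$. After localizing $B$, the $Q_b$ are thus closed points of one affine space over $B$. Take a component of their Zariski closure that dominates $\operatorname{Spec}B$, and embed its coordinate ring in $\mathbb C$ over $B$. We obtain a polynomial $Q$ over $K$ that reduces to $Q_b$ at a dense set of closed points. This remains true over any larger finitely generated subring of $\mathbb C$.

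Invariance and factorization into linear forms are closed conditions. So $Q$ is invariant, and $Q=\prod_j(Z-\omega_j(v))$ with $\omega_j\in\Omega^1_{\mathbf K}$. Since $\sigma$ permutes the $\omega_j$, they are defined over a stable field, and we may assume that each is fixed. Their reductions are closed by (Q4), so they are closed.

On a curve where all the $\omega_j$ vanish, the $p$-curvature is nilpotent at a dense set of closed points. By (Q4), $E$ is regular singular on that curve. This proves Step 1.

Apply Lemmas 2.2 and 2.3 to all these forms. We get $\pi:X\dashrightarrow A$, with $k=\mathbb C(A)$ algebraically closed in $K$. The group $A$ may be trivial.

**Step 2.** *The group $\operatorname{Gal}(E)$ is solvable, and the rank one connections given by its characters are defined over $k$.*

We first record a descent property. Suppose an invariant connection $M$ is spanned by vectors that are horizontal along the fibres of $\pi$. These vectors form an invariant connection $M_0$ over $k$, and $M=K\otimes_kM_0$. By Lemma 3.2:

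> (D) Such an $M$ has commutative Galois group, and its composition factors have rank one and are defined over $k$.

By Step 1 and the Riemann–Hilbert correspondence [De1], the restriction of $E$ to a general fibre is an iterated extension of trivial connections. The same holds on the generic fibre. Indeed, the generic fibre and a very general fibre both arise by extension of constants from the generic fibre of a model over a countable field.

So the vectors of $E$ horizontal along the fibres span a nonzero invariant subconnection. Apply (D) to it, and continue with the quotient. All composition factors of $E$ then have rank one and are defined over $k$. Every character of the connected solvable group $\operatorname{Gal}(E)$ is a product of integer powers of these factors.

**Step 3.** *The group $\operatorname{Gal}(E)$ is nilpotent.*

If not, a maximal torus acts nontrivially on the abelianization of the unipotent radical. So $\operatorname{Ext}^1_{\operatorname{Gal}(E)}(1,\chi)\neq0$ for some nontrivial character $\chi$.

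Since $\sigma^*$ permutes the composition factors of $E$, we may assume that it fixes $\chi$. It then acts on this finite-dimensional Ext space. The action is injective, because an extension that splits over a finite field extension already splits. An eigenvector gives an invariant nonsplit extension $M$, and $\operatorname{Gal}(M)$ is not commutative.

By Step 2, $M$ corresponds to a system $du=\theta u+\beta$. Here $\theta\in\Omega^1_k$ is closed, $\beta\in\Omega^1_K$, and $d\beta=\theta\wedge\beta$. If $\beta$ were exact on the generic fibre, (D) would apply to $M$, which is impossible.

So $\beta$ has a nonzero class in the first de Rham cohomology of the generic fibre. Its Gauss–Manin derivative is $\theta\otimes[\beta]$. By (Q5), the connection $d+\theta$ is regular singular with finite monodromy. Thus $\chi$ has finite order, contradicting the connectedness of $\operatorname{Gal}(E)$. ∎

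## 4. Proof of Theorem B

### 4.1. Local setting

Put $\sigma f=f\circ R$. This map is injective on $\mathbb C[[x]]$: by the chain rule its kernel is stable under the $\partial_i$, and it contains no unit. Extend $\sigma$ and the $\partial_i$ to an algebraic closure of $\mathbb C((x))$, and apply §2.1 with $K_0=\mathbb C(x)$.

For a stable field $K$, let $F_K=K\cdot\mathbb C((x))$, and let $\mathcal O_K$ be the integral closure of $\mathbb C[[x]]$ in $F_K$. Let $X$ be the normalization of $\mathbb C^m$ in $K$. Then $\mathcal O_K$ is the completed local ring of $X$ at a point $o$ above $0$, and $K\cap\mathcal O_K=\mathcal O_{X,o}$. Since $\sigma$ acts locally on $\mathcal O_K$, the map $\phi$ is regular at $o$ and fixes it. For $u\in F_K$ we write $du=\sum\partial_iu\,dx_i$.

Recall that the invariants of any difference field containing $K$ are linearly disjoint from $K$ over $\mathbb C$. This follows by applying $\sigma$ to a shortest linear relation.

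### 4.2. Closed forms at the fixed point

**Proposition 4.1.** *Let $K$ be stable, and let $u\in F_K$ be transcendental over $K$.*

1. *If $du\in\Omega_K^1$ and $\sigma u=\lambda u+g$, with $\lambda\in\mathbb C$ and $g\in K$, then $R$ has a group factor at $0$.*
2. *One cannot have both $du/u\in\Omega^1_K$ and $\sigma u=gu$ with $g\in K$.*

*Proof.* (1) Put $\omega=du$. Since $\sigma u$ is transcendental, $\lambda\ne0$. On $X\times\mathbb A^1$, the map $(x,y)\mapsto(\phi(x),\lambda y+g(x))$ multiplies the closed form $dy-\omega$ by $\lambda$. Let $\pi,A,\eta$ be attached to this form by Lemma 2.2. The substitution $y=u$ kills the form, so $\pi(x,u)\in A(\mathcal O_K)$ by Lemma 2.4(2).

Let $A'$ be the maximal semi-abelian quotient of $A$. It is nonzero: otherwise $dy-\omega=dh$ with $h$ rational and nonconstant, and $h(x,u)$ would be constant.

For general $x$, the map $y\mapsto\pi(x,y)$ is regular on $\mathbb A^1$ by Lemma 2.4(1), so its image in $A'$ is a point. Thus $\pi$ induces a nonconstant map $\pi':X\dashrightarrow A'$, regular at $o$. Translate it so that $\pi'(o)=0$. As $\phi(o)=o$, Lemma 2.2(3) shows that $\pi'$ is a group factor.

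(2) Put $\omega=du/u$, and apply Lemma 2.2 to the invariant form $dy/y-\omega$. Again $\gamma=\pi(x,u)$ lies in $A(\mathcal O_K)$, and now $\sigma\gamma=\gamma+\tau$. Reducing modulo the maximal ideal gives $\tau=0$.

So the coordinates of $\gamma$ are invariant elements of $K(u)$. By linear disjointness they have transcendence degree at most $1$ over $\mathbb C$. Hence $dy/y-\omega=h\,dc$ for some $h,c\in K(y)$, with $h\neq0$ and $c$ nonconstant. Substituting $y=u$ shows that $c(x,u)$ is constant, a contradiction. ∎

The next proposition lets us allow invariant formal series, which $(\mathcal R)$ does not exclude when $m>1$.

**Proposition 4.2.** *Let $K$ be stable and let $\omega\in\Omega^1_K$ be closed. If $\omega=\sum h_j\,dc_j$ with $h_j,c_j\in F_K$ and $\sigma c_j=c_j$, then $\omega=0$.*

*Proof.* We may assume that the $dc_j$ are independent. From $\sum dh_j\wedge dc_j=0$ it follows that each $dh_j$ lies in their span.

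We work in $\operatorname{Spec}(\mathcal O_K\widehat\otimes_{\mathbb C}\mathcal O_K)$, and write $g(x)$, $g(x')$ for the two copies of a function $g$. Let $\Delta_n$ be the graph of $\phi^n$, defined by $g\otimes g'\mapsto g\,\sigma^ng'$.

All the $\Delta_n$ lie in the closure of the locus $c(x)=c(x')$. This closure has finitely many components, so one of them contains $\Delta_i$ and $\Delta_{i+k}$ for some $i$ and some $k>0$. Let $W$ be the closure of the image of that component under $\phi^i\times\mathrm{id}$. Then $W$ is irreducible and satisfies $c(x)=c(x')$. It contains $\Delta_0$ and $\Delta_k$, because $\sigma$ is injective.

The completed local ring at the generic point of $\Delta_0$ is $F_K[[x'-x]]$, in which $g(x')$ is the Taylor series of $g$. There $h_j(x')$ is constant on the formal submanifold $c(x')=c(x)$, since its differential vanishes on it. By faithful flatness of completion, $h_j(x')=h_j(x)$ on $W$. Hence $\omega(x')=\omega(x)$ on $W$. Restricting to $\Delta_k$ gives $\sigma^k\omega=\omega$.

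Let $\pi,A,\eta$ be attached to $\omega$ by Lemma 2.2, so that $\pi\circ\phi^k=\pi+\tau$. The map $\pi(x')-\pi(x)$ kills $\eta$ on $W$. By Lemma 2.4(2) it is regular on the normalization of $W$, which is a local scheme. It equals $0$ above $\Delta_0$ and $\tau$ above $\Delta_k$. Both loci contain the closed point, so $\tau=0$. Then $\pi$ is periodic, hence constant, and $\omega=0$. ∎

### 4.3. A connection from difference Galois theory

Assume assertion (1) of Theorem B, with solution $f$. Let $L\subset\mathbb C((x))$ be generated over $\mathbb C(x)$ by all derivatives of all the $\sigma^if$.

The $\sigma^if$ span a finite-dimensional space, and each satisfies a differential equation in each variable. So $L$ is generated by derivatives of bounded order. Together with $1$, these span a finite-dimensional $\sigma$-stable space $V$.

The spaces $\mathbb C(x)\sigma^nV$ decrease. Replace $V$ by their eventual value, and $L$ by the corresponding field $\mathbb C(x)\sigma^nL$. This field is still transcendental over $\mathbb C(x)$ and stable under $\sigma$ and the $\partial_i$. Let $K$ be the algebraic closure of $\mathbb C(x)$ in $L$, and replace $V$ by $KV$. We now have:

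> $K$ is stable, $L=K(V)\ne K$ is a regular extension of $K$, $1\in V$, and $K\sigma V=V$.

A *difference module* is a finite-dimensional $K$-space with a $\sigma$-semilinear map whose image spans it. Both $V$ and $V_1=V+\sum_iK\partial_iV$ are difference modules, the latter by the chain rule.

For a $\mathbb C$-derivation $D$ of $L$, let $D^\sigma$ be the unique derivation with $D^\sigma\sigma=\sigma D$. It exists because $L/\sigma L$ is finite. The operation $D\mapsto D^\sigma$ preserves brackets and the space $\mathcal H=\sum_iK\partial_i$. Let $C$ be the field of invariants of $L$.

**Lemma 4.3.** *There is a finite-dimensional $K$-space $\mathcal A$ of derivations of $L$ with the following properties, where $\mathfrak g$ denotes the subspace that kills $K$.*

1. *$\mathcal A$ is closed under brackets and under $D\mapsto D^\sigma$. It preserves $K$ and restricts onto $\operatorname{Der}_{\mathbb C}K$.*
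2. *$\mathcal A$ preserves $V$ and $V_1$. Acting by commutators, it preserves every difference submodule of $\operatorname{Hom}_K(V,V_1)$.*
3. *$\mathcal A$ kills $C$, and $L\mathfrak g=\operatorname{Der}(L/KC)$.*

*Proof.* The tensor category generated by $V_1$ is neutral Tannakian over $\mathbb C$ [De3, 6.20]. Let $G$ be its group. The forgetful functor gives a $G$-torsor $\operatorname{Spec}P$ over $K$, where $P$ is the Picard–Vessiot ring and $K\otimes_{\sigma,K}P\cong P$. Each object is $(P\otimes M_0)^G$ for a representation $M_0$ of $G$.

Consider the $\mathbb C$-derivations of $P$ that commute with $G$. By the Atiyah sequence of the torsor, they form an extension of $\operatorname{Der}_{\mathbb C}K$ by $(P\otimes\operatorname{Lie}G)^G$. They are stable under brackets and under $D\mapsto D^\sigma$. They act on every object, compatibly with morphisms and tensor products. In particular they preserve the kernel of $\operatorname{Sym}V_1\to L$, so they act on $L$. Their image $\mathcal A$ satisfies (1) and (2).

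The algebra $K[V_1]$ corresponds to the coordinate ring of an irreducible affine $G$-variety $S$. An element of $C$ defines, by multiplication, an equivariant module map from its ideal of denominators to $K[V_1]$. Conversely, any such map on a nonzero $\sigma$-stable ideal comes from $C$. Invariant rational functions on $S$ have the same description, so $C\cong\mathbb C(S)^G$. Since $\mathcal A$ commutes with these maps, it kills $C$.

By Rosenlicht's theorem, a general orbit in $S$ has codimension $\operatorname{trdeg}_{\mathbb C}C$. Hence $\dim_LL\mathfrak g=\operatorname{trdeg}(L/KC)$, which gives (3). ∎

Choose $\delta_i\in\mathcal A$ agreeing with $\partial_i$ on $K$, and set
$$\xi_i=\partial_i-\delta_i,\qquad\mathfrak h=\mathfrak g+\sum_iK\xi_i\ \subset\operatorname{Der}(L/K).$$

**Proposition 4.4.** *The operators $\nabla_i=[\partial_i,\cdot\,]$ make $\mathfrak h$ an invariant connection over $K$.*

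*Proof.* The space $\mathfrak h$ consists of the elements of $\mathcal A+\mathcal H$ that kill $K$, so it is stable under $D\mapsto D^\sigma$. Restriction to $V$ embeds it as a difference submodule of $\operatorname{Hom}_K(V,V_1)$. Therefore $[\mathcal A,\mathfrak h]\subset\mathfrak h$.

It follows that $[\partial_i,\mathfrak g]\subset[\delta_i,\mathfrak g]+[\xi_i,\mathfrak g]\subset\mathfrak h$. Since the $\partial_i$ commute,
$$[\partial_i,\xi_j]=[\delta_j,\delta_i]+[\delta_j,\xi_i].\tag{4.1}$$
The first term on the right lies in $\mathfrak g$ and the second in $\mathfrak h$. So the commuting operators $\nabla_i$ preserve $\mathfrak h$. Finally, the identity $[D,\xi]^\sigma=[D^\sigma,\xi^\sigma]$ for $D\in\mathcal H$ says that the isomorphism $\sigma^*\mathfrak h\to\mathfrak h$ is horizontal. ∎

### 4.4. Construction of the group factor

Let $\iota:L\otimes_K\mathfrak h\to\operatorname{Der}(L/K)$ be the natural map. It commutes with the operators $[\partial_i,\cdot\,]$.

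**Step 1.** *If $\mathfrak h\ne\mathfrak g$, then over some stable field there is a nonzero closed $1$-form vanishing on $\mathcal F=\mathcal A\cap\mathcal H$.*

Suppose there is none. Work over any stable field $K'$ for which $\operatorname{Gal}(\mathfrak h)$ is connected, hence nilpotent by Theorem C. Elements of $K'$ killed by $\mathcal F$ are constant, since their differentials are closed forms. So the restriction of $\nabla$ to the derivations in $\mathcal F$ has a Galois group $H\subset\operatorname{Gal}(\mathfrak h)$ over $\mathbb C$.

Suppose that $H$ is proper. By (N), it is killed by a homomorphism onto $\mathbb G_a$ or $\mathbb G_m$. This gives a closed form $\theta$ that is not of the form $dg$ (respectively $dg/g$) with $g\in K'$, but agrees with such a form on $\mathcal F$. Their difference contradicts our supposition.

So $H=\operatorname{Gal}(\mathfrak h)$. Consequently, in every subquotient of $\mathfrak h$, subspaces and vectors that are horizontal along $\mathcal F$ are horizontal.

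This applies to $\mathfrak g$, because $[\mathcal A,\mathfrak g]\subset\mathfrak g$. Hence $[\partial_i,\mathfrak g]\subset\mathfrak g$, and so $[\xi_i,\mathfrak g]\subset\mathfrak g$. Thus $\mathfrak g$ acts trivially on $\mathfrak q=\mathfrak h/\mathfrak g$, and $G$ acts on the corresponding representation through a finite group.

The operators $\nabla^0_i=[\delta_i,\cdot\,]$ therefore define an invariant connection on $\mathfrak q$, trivialized by the finite étale algebra $P^{G^\circ}$. By Lemma 2.1 we may choose $K'$ so that it has a horizontal basis. Since $\nabla$ and $\nabla^0$ agree along $\mathcal F$, this basis is also horizontal for $\nabla$. So $\nabla=\nabla^0$ on $\mathfrak q$.

Now (4.1) reads $\nabla_i\xi_j=\nabla_j\xi_i$ in $\mathfrak q$. The coordinates of $\sum\xi_i\,dx_i$ in the horizontal basis are therefore closed forms. They vanish on $\mathcal F$, and they are not all zero because $\mathfrak q\ne0$. This is a contradiction.

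**Step 2.** *If $\iota$ is injective, then $\mathfrak h=\mathfrak g$.*

Suppose that $D=\sum l_i\partial_i$, with $l_i\in L$, kills $C$. By Lemma 4.3(3), $\sum l_i\xi_i$ lies in $L\mathfrak g$. Injectivity gives $\sum l_i\otimes\xi_i=0$ in $L\otimes\mathfrak h/\mathfrak g$, which means $D\in L\mathcal F$.

By duality, any form vanishing on $\mathcal F$ is a linear combination of the $dc$, $c\in C$. If it is closed and defined over a stable field, it is zero by Proposition 4.2. Step 1 now gives $\mathfrak h=\mathfrak g$.

**Step 3.** *The map $R$ has a group factor at $0$.*

If $\iota$ is not injective, put $E=\mathfrak h$ and $N=\ker\iota$. Otherwise $\partial_i\in\mathcal A$ by Step 2. Then the $\partial_i$ preserve $V$, and make it an invariant connection by the chain rule. In that case put $E=V$ and $N=\ker(L\otimes_KV\to L)$. In both cases $N$ is a nonzero differential submodule of $L\otimes_KE$, and $N\cap E=0$.

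By Lemma 2.1 and Theorem C, there is a stable field $K'$ over which $\operatorname{Gal}(E)$ is connected and nilpotent. Put $L'=L\otimes_KK'\subset F_{K'}$. The submodule $N\otimes K'$ does not come from a submodule of $E\otimes K'$. So the Galois group of $E$ over $L'$ is a proper subgroup of its Galois group over $K'$. By (N) and the Galois correspondence, $L'$ contains an element $u$, transcendental over $K'$, with $du\in\Omega^1_{K'}$ or $du/u\in\Omega^1_{K'}$.

In the second case $u$ corresponds to a character of $\operatorname{Gal}(E)$. This character is a product of powers of the composition factors of $E$, which $\sigma^*$ permutes. After replacing $\sigma$ by a power, $\sigma(du/u)=du/u+dg/g$ with $g\in K'$. So $\sigma u\in K'u$, contrary to Proposition 4.1(2).

Hence the $\mathbb C$-space $\{u\in L':du\in\Omega^1_{K'}\}/K'$ is nonzero. It is stable under $\sigma$. It has finite dimension, because linearly independent classes are algebraically independent by Ostrowski's theorem. An eigenvector satisfies the hypotheses of Proposition 4.1(1). This proves that (1) implies (2).

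### 4.5. End of the proof of Theorem B

Conversely, take a group factor, with $\phi$ lifting $R^k$. Replace $A$ by the subgroup generated by the image of $\pi$. Then $\pi^*$ is injective on invariant forms.

Let $\eta\neq0$ be an invariant form with $\alpha^*\eta=\mu\eta$. Let $w\in\widehat{\mathcal O}_{X,o}$ be the primitive of $\pi^*\eta$ that vanishes at $o$. Then $w\circ\phi=\mu w$ and $\mu\ne0$. Moreover $w$ is transcendental, since a nonzero logarithmic form is not exact on any finite cover.

Let $Z^n+p_1Z^{n-1}+\dots+p_n$ be the minimal polynomial of $w$ over $\mathbb C((x))$. Its coefficients lie in $\mathbb C[[x]]$, and its uniqueness gives
$$p_i\circ R^k=\mu^ip_i .$$
The conjugates of $w$ have algebraic partial derivatives, so the $p_i$ are differentially algebraic. At least one is transcendental, because $w$ is. This proves that (2) implies (1).

The series $p_n$ is nonzero and has no constant term. Its lowest homogeneous part shows that $\mu^n$ is a monomial in the multipliers. The eigenvalues of $\alpha$ on $H_1(A,\mathbb Z)$ are the numbers $\mu$ and their complex conjugates, so each $\mu$ is an algebraic integer.

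Suppose all of them had modulus at most $1$. By Kronecker's theorem they would be roots of unity, so $\alpha^j-\mathrm{id}$ would fail to be surjective for some $j\geq1$. The map $X\dashrightarrow A/(\alpha^j-\mathrm{id})A$ would then be nonconstant and periodic, contradicting §2.1. Hence $|\mu|>1$ for some $\mu$. This completes the proof of Theorem B, and Theorem A follows. ∎
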